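\documentclass[11pt]{amsart}
\usepackage{amssymb,amscd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{strategy}[thm]{Strategy}
\newtheorem*{ttm}{Theorem}
\newtheorem{quest}{Question}

\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\dfn}[1]{\emph{#1}}

\begin{document}

\title{Legendrian Unknots and Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the homotopy type of the space of all Legendrian unknots in the standard contact $S^3$. The component with $a$ positive and $b$ negative stabilizations is equivalent to $U(2)\times\Rat_k$, where $\Rat_k$ is the space of based rational maps of degree $k=\min(a,b)$. From this we deduce the homotopy type of the space of transversal unknots, and an $h$-principle for Legendrian unknots in dimensions below $k$.
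\end{abstract}

\maketitle

\section{Introduction}

To classify Legendrian knots is to compute $\pi_0$ of a space of embeddings. Eliashberg and Fraser \cite{EF} did this for the unknot. Etnyre and Honda \cite{EH} brought convex surfaces and bypasses to the problem, solved it for torus knots and the figure eight knot, and asked which knots are determined by their classical invariants. We now know that each knot type in $S^3$ has finitely many Legendrian representatives with a given Thurston-Bennequin invariant \cite{CGH}, and that Legendrian isotopy in $S^3$ is decidable \cite{DP}.

Far less is known about the topology of the components themselves. K\'alm\'an \cite{Ka} found essential loops of Legendrian knots that are smoothly trivial. Using a theorem of Eliashberg and Mishachev \cite{EM}, Fern\'andez, Mart\'inez-Aguirre and Presas \cite{FMP} computed the homotopy types of several components, among them those of unknots stabilized with only one sign. Fern\'andez and Min \cite{FM} extended such computations to cables. When an unknot has stabilizations of both signs, its complement is virtually overtwisted and its spanning disks have many possible dividing sets. To our knowledge, none of these components had been identified.

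Let $\Rat_k$ be the space of holomorphic maps $f\colon \C P^1\to\C P^1$ of degree $k$ with $f(\infty)=0$. By Donaldson \cite{Do}, this is also the moduli space of framed $SU(2)$ monopoles of charge $k$. All our knots are parametrized. Our main result is:

\begin{ttm}
Let $a,b\geq0$ and $k=\min(a,b)$. The space of Legendrian unknots in the standard contact $S^3$ with $\tb=-1-a-b$ and $r=a-b$ is homotopy equivalent to
$$U(2)\times \Rat_k.$$
\end{ttm}

\noindent
These are all the Legendrian unknots. The case $k=0$ is the one treated in \cite{FMP}. There is a transversal counterpart:

\begin{ttm}
The space of transversal unknots with self-linking number $-1-2k$ is homotopy equivalent to $S^3\times\Rat_k$.
\end{ttm}

Much is known about $\Rat_k$. For $k\geq1$ its fundamental group is $\Z$ \cite{Se}, and its homology is that of the braid group on $2k$ strands \cite{CCMM}. Thus a component with stabilizations of both signs has fundamental group $\Z^2$, and torsion of every prime order occurs in the homology of the space of Legendrian unknots.

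For a family of Legendrian knots, the role of the classical invariants is played by the underlying family of \dfn{formal} Legendrian knots. We can therefore ask the question of Etnyre and Honda for families. For the unknot we prove:

\begin{ttm}
On the component above, the map from Legendrian knots to formal Legendrian knots is bijective on $\pi_j$ for $1\le j<k$ and surjective on $\pi_k$. It is always injective on $\pi_1$. For $k=2$ its kernel on $\pi_2$ is infinite cyclic.
\end{ttm}

\noindent
So loops of Legendrian unknots are determined by their formal invariants, but $2$-spheres of unknots with $\tb=-5$ and $r=0$ are not. The surjectivity statement has a consequence for every knot type (Corollary~\ref{allknots}).

Rational maps appear for the following reason. The complement of the unknot is a circle bundle over a disk, and the contact structure can be made tangent to the fibers except over one point for each stabilization. This picture goes back to the work of Giroux \cite{Gi3} and Honda \cite{Ho2} on circle bundles. In a family, points of equal sign may collide, while points of opposite sign may not. They are thus the zeros and poles of a rational function. We show that this description loses no homotopical information.

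Our argument uses spanning disks in an essential way, and it does not settle the other knot types of \cite{EH}.

\begin{quest}
What is the homotopy type of the space of all Legendrian figure eight knots, or of all Legendrian representatives of a nontrivial torus knot?
\end{quest}

\section{Basic contact geometry and homotopy theory}

Contact structures are positive and cooriented, and contactomorphisms preserve coorientations. When a germ is prescribed along a closed set, a compact family must agree with it on a common neighborhood. \dfn{Equivalence} and \dfn{contractible} are meant in the weak sense. The spaces of knots in the introduction are Fr\'echet manifolds, so for them the distinction does not matter. We rely on two deep theorems.

\begin{thm}[Eliashberg and Mishachev \cite{EM}]\label{EM}
The space of tight contact structures on $B^3$ with a prescribed convex boundary germ, having connected dividing set, is contractible. The inclusion $U(2)\to\Cont(S^3,\xi_{std})$ is an equivalence.
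\end{thm}

\begin{thm}[Hatcher \cite{Ha}]\label{hatcher}
The group of diffeomorphisms of a solid torus fixing the boundary is contractible. So is the space of smooth unknots in $S^3$ with a given initial point and direction.
\end{thm}

We write $|\cdot|$ for the nerve of a poset and for the realization of a semi-simplicial space. Homotopy colimits and realizations commute with each other and preserve termwise equivalences. In particular, the homotopy colimit of contractible spaces indexed by a poset $\cP$ is equivalent to $|\cP|$. Our main homotopical tool is the following.

\begin{lem}[Covering Lemma {\cite[Theorem A.3.1]{Lu}}]\label{cover}
Let $p\mapsto U_p$ be an order-preserving map from a poset to the open subsets of a space $X$. If the poset $\{p: x\in U_p\}$ is contractible for every $x\in X$, then $\hocolim U_p\to X$ is an equivalence.
\end{lem}

Recall that a nonempty poset is contractible if it is directed upward or downward.

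\subsection{Legendrian unknots and their complements}

Let $L\subset S^3$ be a Legendrian unknot and $\cL$ its component in the space of Legendrian embeddings. The group $U(2)$ acts simply transitively on the unit vectors of $\xi_{std}$. Hence $\cL\cong U(2)\times\cL^0$, where $\cL^0$ consists of the knots with the same initial point and direction as $L$.

Let $N$ be a standard neighborhood of $L$ and $V$ the complementary solid torus. Let $\E(N)$ be the component of the inclusion in the space of contact embeddings $N\to S^3$. Let $\X(V)$ be the component of $\xi_{std}$ in the space of contact structures on $V$ with its boundary germ.

\begin{prop}\label{complement}
There are equivalences $\cL^0\simeq U(2)\backslash\E(N)\simeq\X(V)$. Under the second, restriction to a smaller standard neighborhood $N'\subset N$ with the same core knot type corresponds to extension by $\xi_{std}|_{N\setminus N'}$.
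\end{prop}

\begin{proof}
The restriction $\E(N)\to\cL$ is an equivariant equivalence, by the Legendrian neighborhood theorem with parameters. Let $G=\Cont(S^3)$, and let $H$ be the subgroup fixing $N$ pointwise. Contact isotopy extension gives $\E(N)=G/H$. By Theorem~\ref{EM}, the space $U(2)\backslash G$ is contractible, so $U(2)\backslash G/H\simeq BH$. By Gray stability, $\X(V)$ is the quotient by $H$ of the diffeomorphism group of $V$ rel boundary. By Theorem~\ref{hatcher} this is $BH$ as well. Both identifications are natural in $N$.
\end{proof}

\subsection{Divisors}

For a surface $S$, let $\Div_{a,b}(S)$ be the space of pairs $(d_+,d_-)$ of effective divisors on $S$ of degrees $a$ and $b$ with disjoint supports. We omit $S$ when it is an open disk.

\begin{lem}\label{euclid}
If $a\leq b$, then $\Div_{a,b}\simeq\Rat_a$, and adding a distant point to $d_-$ is an equivalence $\Div_{a,b}\to\Div_{a,b+1}$.
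\end{lem}

\begin{proof}
Identify $\Div_{a,b}(\C)$ with the pairs $(p,q)$ of coprime monic polynomials of degrees $a$ and $b$. The map $(p,q)\mapsto (q\bmod p)/p$ is a bundle over $\Rat_a$ with affine fibers. Now confine the roots to the unit disk, and add the point $-2$ to $d_-$. This multiplies $q$ by $z+2$. The homotopy $t(z+1)+1$ joins this factor to $1$ without vanishing on the disk, so the two maps to $\Rat_a$ agree up to homotopy.
\end{proof}

We need a combinatorial model for these spaces. Let $R=[0,1]^2\subset\C$, with coordinate $z=x+iy$, interior $R^\circ$ and open bottom edge $I$. Put $R^\flat=R^\circ\cup I$. A \dfn{cell} is either a closed disk in $R^\circ$ or a closed half-disk in $R^\flat$ cut off by an arc transverse to $I$. Cells of the second kind are \dfn{bottom cells}.

A \dfn{system} of type $(a,b)$ is a finite set of disjoint cells, each with a sign and a positive integer weight. The weights of the positive cells must add up to $a$, and those of the negative cells to $b$. We write $P\leq P'$ if each cell of $P$ lies in a cell of $P'$ of the same sign, and each weight of $P'$ is the sum of the weights inside that cell. Let $\cP$ be the poset of systems of type $(a,b)$. Let $\cP^\circ$ consist of those with no bottom cell, and $\cP^\partial$ of those with at least one.

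\begin{lem}\label{nerves}
We have $|\cP^\circ|\simeq\Div_{a,b}$. The inclusion $|\cP^\circ|\to|\cP|$ is an equivalence, and so is $|\cP^\partial|\to|\cP|$ when $a+b>0$.
\end{lem}

\begin{proof}
Let $W_P\subset\Div_{a,b}(R^\flat)$ be the open set where the relative interior of each cell of $P$ contains as many points of its sign as its weight. It is a product of symmetric products of disks and half-disks, so it is contractible. For a given $d$, the systems $P$ with $d\in W_P$ are directed downward, since we can take small cells about the points of $d$. The Covering Lemma gives $|\cP|\simeq\Div_{a,b}(R^\flat)$. In the same way $|\cP^\circ|\simeq\Div_{a,b}(R^\circ)$, and $|\cP^\partial|$ is equivalent to the subspace $Z$ of pairs with a point on $I$. In the last case, $W_P\cap Z$ is contracted by pushing the points of each bottom cell onto $I$.

These equivalences commute with the inclusions. Pushing points upward shows that $\Div_{a,b}(R^\circ)\to\Div_{a,b}(R^\flat)$ is an equivalence. Translating downward retracts $\Div_{a,b}(R^\flat)$ onto $Z$.
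\end{proof}

In \cite{EH} one classifies the knots that do not destabilize and shows that all the others do. We follow a parametric form of this plan.

\begin{strategy}\label{strategy}
To compute the homotopy type of $\X(V)$:
\begin{enumerate}
\item Show that it is contractible when all stabilizations have the same sign.
\item Show that the space of all nonempty collections of disjoint bypasses is contractible.
\item Match bypasses with points of a divisor lying on $I$, and induct on the number of stabilizations.
\end{enumerate}
\end{strategy}

\noindent
The use of a complex of destabilizations in Step 2 is borrowed from homological stability \cite{RW}.

\section{Convexity in families}

We assume familiarity with convex surfaces and bypasses, as in \cite{EH,Ho1}. Corners are rounded without comment.

\subsection{Flexibility}

We use Giroux's Flexibility Theorem with parameters, in the following form.

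\begin{thm}[Giroux \cite{Gi1}; see also \cite{GM,FMP}]\label{flex}
Let $S$ be a compact surface in a $3$-manifold or in its boundary, with a dividing set $\Gamma$ and a nonisolating collection of arcs and curves. Consider the contact structures for which $S$ is convex and divided by $\Gamma$, and for which $\partial S$ and the given arcs and curves are Legendrian. The inclusion of the subspace with any one prescribed germ along $S$ is an equivalence. Adding a fixed invariant collar to a convex boundary is also an equivalence.
\end{thm}

When $S$ is a disk, we may let $\Gamma$ vary in its isotopy class, since that class is a contractible space of arc systems. Tightness is constant on path components, by Gray stability. Combining these remarks with Theorem~\ref{EM}, we get:

\begin{cor}\label{balls}
Suppose a solid torus with convex boundary is cut into balls by disjoint meridional disks and bypasses. The space of tight structures for which these surfaces are convex, with given dividing sets, is empty or contractible.
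\end{cor}

\subsection{Tight contact structures on solid tori}

Let $\theta$ be the coordinate on $S^1=\mathbb R/2\pi\Z$. A contact structure on $R\times S^1$ is \dfn{fibered} over an open set $U\subset R$ if there it equals
$$\ker\re(e^{i\phi}dz),\qquad \phi\colon U\times S^1\to S^1,$$
where $\phi$ is an orientation-preserving diffeomorphism on each fiber. Equivalently, the fibers over $U$ are Legendrian with twisting $-1$. The \dfn{winding} around a closed curve in $U$ is the degree of $\phi(\cdot,0)$ on that curve.

Fix a fibered germ over $\partial R$ with winding $m\geq0$, such that $\phi-\theta$ depends only on $z$ and vanishes near $I$. Any two fibered germs with the same winding differ by a fiber-preserving diffeomorphism, so this choice is harmless. The boundary torus is convex. It has two dividing curves, which together meet a fiber twice and an efficient meridian $2(m+1)$ times. We call their slope $-(m+1)$, so that the meridian has slope $0$ and the fiber has slope $\infty$.

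A contact structure with this germ has \dfn{type} $(a,b)$ if the indices of the positive and negative singular points of $R\times\{0\}$ add up to $-a$ and $-b$ respectively. Thus $a+b=m$. The type is an isotopy invariant, and it is additive when $R$ is cut along arcs or circles over which the structure is fibered. By Theorem~\ref{flex}, the type also makes sense for other convex boundary germs with the same dividing set. We need the following part of the classification of tight structures.

\begin{thm}[Giroux \cite{Gi2}, Honda \cite{Ho1}]\label{classification}
Tight structures with the above germ are classified up to isotopy by their types, which are the pairs $a,b\geq0$ with $a+b=m$. In such a structure, a boundary-parallel convex torus has slope in $[-(m+1),0)$. If it has two dividing curves of slope $-(m+1)$, it cuts off an invariant collar. Attaching a basic slice with outer slope $-(m+2)$ gives a tight structure of type $(a+1,b)$ or $(a,b+1)$, according to its sign.
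\end{thm}

Let $\X_{a,b}$ be the space of tight structures of type $(a,b)$. The complement of the Legendrian unknot with $\tb=-1-a-b$ and $r=a-b$ has type $(a,b)$ or $(b,a)$, depending on conventions. All our statements are symmetric in $a$ and $b$, and we take the first convention. Proposition~\ref{complement} then gives
\begin{equation}\label{LX}
\cL^0\simeq\X_{a,b}.
\end{equation}

Call a type \dfn{pure} if $ab=0$. Step 1 of Strategy~\ref{strategy} is the next lemma, which is equivalent to the result of \cite{FMP} on unknots. We include a proof because we will use its method again.

\begin{lem}\label{pure}
If $(a,b)$ is pure, then $\X_{a,b}$ is contractible.
\end{lem}

\begin{proof}
By Theorem~\ref{flex}, we may change the boundary germ so that it has a band of efficient Legendrian meridians. These bound a product family of disks $D\times(0,1)$. A \dfn{test disk} is the graph of a function $D\to(0,1)$ that is constant near $\partial D$. Order test disks by pointwise strict inequality. For a finite nonempty chain $\tau$ of test disks, let $U_\tau$ be the open set of structures for which all disks of $\tau$ are convex.

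Convexity is $C^\infty$-dense, so for each contact structure the convex test disks are directed upward. Their chains therefore form a contractible poset, and the Covering Lemma gives
\begin{equation}\label{test}
\X_{a,b}\simeq\hocolim_\tau U_\tau .
\end{equation}
A convex test disk has $m+1$ dividing arcs. In the pure case its relative Euler class is extremal, so these arcs cut off $m+1$ half-disks of one fixed sign. The dividing set is thus unique, and each $U_\tau$ is contractible by Corollary~\ref{balls}. Hence $\X_{a,b}$ is equivalent to the nerve of the directed poset of all test disks.
\end{proof}

\subsection{Bypasses and their patterns}

The annulus $A=I\times S^1$ is divided by the two arcs $\Gamma=\{\theta\in\pi\Z\}$. Define $\X^\flat_{a,b}$ like $\X_{a,b}$, except that along $A$, away from its ends, we require only that $A$ be convex and divided by $\Gamma$. The inclusion $\X_{a,b}\to\X^\flat_{a,b}$ is an equivalence by Theorem~\ref{flex}.

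An \dfn{attaching arc} is an arc $\alpha=\{(x(\theta),\theta)\}\subset A$ with $x'>0$, where $\theta$ runs over $[0,2\pi]$ or over $[\pi,3\pi]$. It is one turn of a helix and meets $\Gamma$ three times. Given a \dfn{height} $h\in(0,1)$, we say that the rectangle $\alpha\times\{0\le y\le h\}$ is a \dfn{bypass} for $\xi$ if it is convex with Legendrian boundary, and its dividing set is one arc with both ends on $\alpha$.

An attaching arc winds in the same direction as an efficient meridian. So a bypass along it cuts off a basic slice. What remains is a solid torus of type $(a-1,b)$ for one of the two ranges of $\theta$, and of type $(a,b-1)$ for the other. We call $\alpha$ \dfn{positive} or \dfn{negative} accordingly.

Disjointness of attaching arcs is expressed by strict inequalities between their functions $x(\theta)$. So each component of the space of ordered tuples of disjoint attaching arcs is convex. We call these components \dfn{patterns}. Two disjoint arcs are \dfn{separated} if the same one lies entirely to the left of the other on every line $\theta=\text{const}$. Otherwise they are \dfn{interleaved}. Arcs of the same sign are interleaved exactly when their projections to $I$ overlap, and neither projection can contain the other.

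A \dfn{cluster} is a class of the equivalence relation generated by interleaving. A pattern is \dfn{good} if all arcs in each cluster have the same sign. In a good pattern the clusters are ordered from left to right. The pattern is determined by this order, the signs, and the order of the endpoints within each cluster. The \dfn{weight} of a cluster is the largest number of pairwise separated arcs in it. For a good pattern $\sigma$, let $g(\sigma)=(g_+,g_-)$ record the total weights of the positive and negative clusters.

\begin{lem}\label{patterns}
Let $\sigma$ be a pattern.
\begin{enumerate}
\item Some $\xi\in\X^\flat_{a,b}$ has bypasses with pattern $\sigma$ if and only if $\sigma$ is good, $g_+\le a$ and $g_-\le b$. Removing a neighborhood of these bypasses then leaves a solid torus of type $(a,b)-g(\sigma)$.
\item Let $\sigma$ be good and $\epsilon>0$. Over any interval of length greater than $4\pi\epsilon(g_++g_-)$, the pattern $\sigma$ contains a tuple of arcs of the form $x=s+\epsilon\theta$.
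\end{enumerate}
\end{lem}

\begin{proof}
First consider two arcs of opposite signs. They can be placed so that the second half of one runs alongside the first half of the other. Depending on which side it runs, the arcs are separated or interleaved. By the rule for bypass attachment, exactly one of the two sides produces a contractible dividing curve; this is the simplest pinwheel of \cite{HKM}. Separated arcs give two successive basic slices, which is tight by Theorem~\ref{classification}. So interleaved arcs of opposite signs cannot both carry bypasses, and only good patterns occur.

Next consider one cluster of weight $g$, say positive. Order its arcs by their left endpoints. Let $G_1$ consist of the first arc and all arcs interleaved with it. Form $G_2$ in the same way from the remaining arcs, and so on. Arcs in one group are pairwise interleaved, while the first arcs of the groups are pairwise separated. So there are $g$ groups. Arcs in distinct nonconsecutive groups are separated.

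Choose distinct real numbers $t_\alpha$, increasing within each group, such that for $\alpha\in G_i$ and $\beta\in G_{i+1}$ we have $t_\alpha<t_\beta$ exactly when $\alpha$ and $\beta$ are separated. This can be done one group at a time, by copying the order in which the left endpoints of $G_{i+1}$ fall among the right endpoints of $G_i$. Let $\gamma_1,\dots,\gamma_g$ be consecutive turns of a helix $x=s+\epsilon\theta$. Replace each $\alpha\in G_i$ by $\gamma_i$ translated by $\eta t_\alpha$, for a small $\eta>0$. This preserves the order of all endpoints. Placing the clusters side by side proves (2).

In a solid torus of type $(g,0)$, a convex meridional disk contains bypasses along $g$ consecutive turns of a helix. By the previous paragraph, parallel copies of this disk contain disjoint bypasses realizing the whole cluster. Attach first those along the $g$ pairwise separated arcs. This leaves a solid torus of slope $-1$. The remaining attachments leave some fiber that meets the dividing set only twice. So they can only produce the slope $\infty$, or two dividing curves of integer slope. By Theorem~\ref{classification} the slope stays $-1$, and the additional layer is invariant.

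A neighborhood of the bypasses is determined by their pattern. Thus a cluster of weight $g$ always cuts off exactly $g$ basic slices of its sign. Part (1) now follows from Theorem~\ref{classification}.
\end{proof}

\subsection{The space of bypasses}

Let $\B_n$ be the space whose points consist of a structure $\xi\in\X^\flat_{a,b}$ and an ordered $(n+1)$-tuple of disjoint attaching arcs with heights, whose rectangles are bypasses for $\xi$. Forgetting arcs makes $\B_\bullet$ a semi-simplicial space over $\X^\flat_{a,b}$.

Let $\B_\sigma\subset\B_n$ be the part with pattern $\sigma$. By smooth isotopy extension it fibers over the contractible space of arcs and heights. So Theorem~\ref{flex} and Lemma~\ref{patterns} give
\begin{equation}\label{Bsigma}
\B_\sigma\simeq\X_{(a,b)-g(\sigma)}
\end{equation}
whenever $\B_\sigma$ is nonempty. The equivalence is obtained by fixing the rectangles and the contact structure near them. We now carry out Step 2 of Strategy~\ref{strategy}.

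\begin{prop}\label{resolution}
If $m=a+b>0$, then $|\B_\bullet|\to\X^\flat_{a,b}$ is an equivalence.
\end{prop}

\begin{proof}
We begin by normalizing the boundary. Fix a closed interval $J\subset I$, and choose $\epsilon$ so that $J$ has length greater than $4\pi\epsilon(m+2)$. The helices $x=s+\epsilon\theta$ foliate $J\times S^1$. Restrict to attaching arcs that are turns of these helices over the interior of $J$, and to small heights. By Lemma~\ref{patterns}(2), such tuples form a nonempty convex subset of each pattern that occurs. So this restriction does not change the homotopy type of $\B_n$.

Choose a narrow band of these helices whose ends miss $\Gamma$. Each helix in the band meets $\Gamma$ in the same number $c>2m+2$ of points. Close the helices up to a band of meridians, using arcs outside $J\times S^1$ that meet the dividing set efficiently. These arcs cross it $c-2m-2$ times, in the opposite direction.

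By Theorem~\ref{flex}, we may replace our boundary conditions by one fixed germ for which all the helices and all these meridians are Legendrian. We do this in $\X^\flat_{a,b}$ and in every $\B_n$ at once, and keep the same notation. The meridians bound a product family of disks $D\times(0,1)$. We choose it so that each of our rectangles lies in a single level or misses the family.

Define test disks and the open sets $U_\tau$ as in Lemma~\ref{pure}, so that (\ref{test}) holds. Let $\B_{n,\tau}\subset\B_n$ be the open set where the disks of $\tau$ are convex and disjoint from the bypasses. Finitely many rectangles miss all levels sufficiently close to $1$. So for each point of $\B_n$, the convex test disks missing its bypasses are again directed upward. Hence $\B_n\simeq\hocolim_\tau\B_{n,\tau}$. It now suffices to show that $|\B_{\bullet,\tau}|\to U_\tau$ is an equivalence for each $\tau$.

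Fix a component $U$ of $U_\tau$. By Corollary~\ref{balls}, it is contractible and is specified by the dividing sets on the disks of $\tau$. Call a tuple of arcs disjoint from $\tau$ \dfn{admissible} if it carries bypasses disjoint from $\tau$ for some $\xi\in U$. Admissible tuples form a semi-simplicial space $K_\bullet$. The part of $\B_{n,\tau}$ over $U$ fibers over $K_n$, and the fibers are contractible by Corollary~\ref{balls}. We are reduced to showing that $|K_\bullet|$ is contractible.

Take a disk $D_0$ of $\tau$. The endpoints of its dividing arcs alternate with the points where $\partial D_0$ crosses the dividing set of the torus. Of these endpoints, $c-1$ lie between crossings on the helix, and $c-2m-1$ lie elsewhere. Since $m>0$, some dividing arc has both ends among the former. An innermost such arc gives a bypass along a turn $\gamma$ of the helix.

For small $\eta>0$, let $\gamma_\eta$ be the translate of $\gamma$ by $\eta$. Let $K^\eta_\bullet\subset K_\bullet$ consist of the tuples that miss the closed band swept out by translating the helix of $D_0$ by amounts in $[0,\eta]$. Take such a tuple and a structure $\xi\in U$ realizing it. A close parallel copy of $D_0$ misses $\tau$ and the given bypasses. Its boundary can be slid across this band of Legendrian helices without meeting them, and it then provides a bypass along $\gamma_\eta$. An isotopy puts this bypass in standard position. So the tuple remains admissible when $\gamma_\eta$ is appended to it.

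Thus $K_\bullet$ is nonempty, and $|K^\eta_\bullet|\to|K_\bullet|$ extends over a cone with vertex $\gamma_\eta$. As $\eta\to0$, the open subspaces $K^\eta_\bullet$ exhaust $K_\bullet$. Therefore $|K_\bullet|$ is contractible.
\end{proof}

\section{Solid Tori}

In this section we compute the homotopy type of $\X_{a,b}$. For a system $P\in\cP$, let $\X_P\subset\X^\flat_{a,b}$ consist of the structures satisfying the following conditions.
\begin{itemize}
\item They are fibered near the closure of the complement of the cells, with the standard germ along the part of $A$ outside the bottom cells.
\item Over each cell of weight $w$, they have type $(w,0)$ or $(0,w)$, according to the sign of the cell.
\end{itemize}
Types are additive, so $P\leq P'$ implies $\X_P\subset\X_{P'}$. If $P\in\cP^\circ$, then $\X_P\subset\X_{a,b}$.

\begin{thm}\label{solid}
The map $\hocolim_{P\in\cP^\circ}\X_P\to\X_{a,b}$ is an equivalence. Consequently
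$$\X_{a,b}\simeq\Div_{a,b}\simeq\Rat_{\min(a,b)}.$$
\end{thm}

The second sentence follows from the first by Lemmas~\ref{euclid} and~\ref{nerves}, together with:

\begin{lem}\label{XP}
Every $\X_P$ is contractible.
\end{lem}

\begin{proof}
We first show that $\X_P$ is nonempty. If $m>0$, the outermost basic slice of a structure of type $(a,b)$ gives a bypass along an attaching arc. After an isotopy, a neighborhood of this bypass lies over a bottom cell of weight one. It is cut off by a convex annulus with two spanning dividing arcs, and by flexibility we can make the structure fibered near this annulus and near $A$. By induction we obtain a tight structure in $\X_Q$, for some system $Q$ of $m$ interior cells of weight one. A diffeomorphism of $R$ supported in $R^\circ$ carries $Q$ to a system below $P$. Its product with the identity of $S^1$ preserves the fibered condition, so $\X_P\neq\emptyset$.

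Now restrict to the complement of the cells. The homotopy class of $\phi$ there, relative to its prescribed boundary values, is determined by the weights. So the possible functions $\phi$, lifted to real values against one of them, form a convex set. Fiberwise diffeomorphisms act transitively on this set, and hence restriction is a fibration. Its fiber is the tight part of a product, over the cells, of spaces of pure type. That product is contractible by Lemma~\ref{pure}. It contains a tight structure, so all its members are tight.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{solid}]
We induct on $m=a+b$. For $m=0$ the poset has one element, and both spaces are contractible. Let $m>0$. By Lemmas~\ref{nerves} and~\ref{XP}, it suffices to prove that $\hocolim_{\cP^\partial}\X_P\to\X^\flat_{a,b}$ is an equivalence.

For $P\in\cP^\partial$, let $\B_{P,n}\subset\B_n$ be the subspace where $\xi\in\X_P$ and each bypass lies over the relative interior of a bottom cell of $P$. These subspaces increase with $P$. We get a commutative square
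$$\begin{CD}
\hocolim_{\cP^\partial}|\B_{P,\bullet}| @>>> |\B_\bullet|\\
@VVV @VVV\\
\hocolim_{\cP^\partial}\X_P @>>> \X^\flat_{a,b}.
\end{CD}$$
The right arrow is an equivalence by Proposition~\ref{resolution}. We will show that the left and top arrows are equivalences as well.

We first describe $\B_{P,n}$. Fix a pattern $\sigma$ with $\B_\sigma\neq\emptyset$, and let its clusters have weights $g_1,\dots,g_l$ from left to right. A point of $\B_{P,n}\cap\B_\sigma$ determines a weakly order-preserving map $f$ from the clusters to the bottom cells of $P$. Apply Lemma~\ref{patterns} over each bottom cell. It shows that $f$ occurs exactly when it preserves signs and the total weight sent to each cell is at most the weight of that cell. Call such an $f$ a \dfn{placement}, and let $\B_{P,f}$ be the corresponding subspace.

For a given placement, the space of arcs and heights is contractible. Removing the bypasses from each cell leaves a solid torus of pure type. So, as in Lemma~\ref{XP},
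\begin{equation}\label{BPf}
\B_{P,f}\ \text{is contractible.}
\end{equation}

\medskip\noindent
\emph{The left arrow.} Fix $P\in\cP^\partial$, fix the fibered structure outside its cells, and choose one bottom cell $E$. Run the proof of Proposition~\ref{resolution} in the solid torus $E\times S^1$, which has positive weight, and carry along the arcs that lie over the other bottom cells. Over a given tuple of arcs, each other cell contributes a space of pure type or the empty set. So the fibers over admissible tuples are still contractible. The cone vertex $\gamma_\eta$ lies over $E$ and does not interact with the other cells. Hence $|\B_{P,\bullet}|\to\X_P$ is an equivalence.

\medskip\noindent
\emph{The top arrow.} It suffices to treat one pattern $\sigma$ at a time. Let $\cP_\sigma$ be the poset of pairs $(P,f)$, where $f$ is a placement. Here $(P,f)\leq(P',f')$ if $P\le P'$ and $f'$ is induced by $f$. We must prove that
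\begin{equation}\label{goal}
\hocolim_{(P,f)\in\cP_\sigma}\B_{P,f}\longrightarrow\B_\sigma
\end{equation}
is an equivalence.

Put $(a',b')=(a,b)-g(\sigma)$. Choose disjoint bottom cells $E_1,\dots,E_l$ from left to right, with the signs and weights of the clusters. Choose a square $R'\subset R^\circ$ above them. Outside $R'\times S^1$, fix a contact structure that is fibered away from the $E_i$ and has the corresponding pure type over each $E_i$. Choose it, together with rectangles, so that it has the bypasses of the $i$th cluster over $E_i$. Extension by these data defines a map
$$j\colon\X_{a',b'}\to\B_\sigma,$$
where the source is formed over $R'$.

The solid torus left by removing the bypasses contains $R'\times S^1$, and the two have the same boundary slope. By Theorem~\ref{classification}, the region between their boundaries is an invariant collar. So $j$ is the equivalence (\ref{Bsigma}).

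Let $\cP'$ be the poset of systems of type $(a',b')$ in the interior of $R'$. Adding the cells $E_i$, with the evident placement, defines $\iota\colon\cP'\to\cP_\sigma$. We have a commutative square
$$\begin{CD}
\hocolim_{Q\in\cP'}\X_Q @>>> \X_{a',b'}\\
@VVV @VVjV\\
\hocolim_{\cP_\sigma}\B_{P,f} @>>> \B_\sigma .
\end{CD}$$
Since $a'+b'<m$, its top arrow is an equivalence by induction. By Lemma~\ref{XP} and (\ref{BPf}), its left arrow is equivalent to $|\iota|\colon|\cP'|\to|\cP_\sigma|$.

To identify this last map, let $Z_\sigma$ be the space of tuples $(x_1,\dots,x_l;d)$ of the following kind. The points $x_1\leq\dots\leq x_l$ lie on $I$, and $d\in\Div_{a',b'}(R^\flat)$. Moreover, adding each $g_ix_i$ to $d$, with the sign of its cluster, must give an element $\bar d$ of $\Div_{a,b}(R^\flat)$. To $(P,f)$ associate the open subset of $Z_\sigma$ where $\bar d\in W_P$ and each $x_i$ lies in the cell $f(i)$. This subset is a product of convex sets and symmetric products of cells, so it is contractible. The pairs $(P,f)$ containing a given point are directed downward. As in Lemma~\ref{nerves}, we get $|\cP_\sigma|\simeq Z_\sigma$.

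Under this equivalence, $|\iota|$ becomes the inclusion of the subspace where the $x_i$ are fixed points of the $E_i$ and $d$ lies inside $R'$. That inclusion is an equivalence: first push $d$ into $R'$, and then move the $x_i$ linearly to the fixed points. This proves that (\ref{goal}) is an equivalence, and completes the induction.
\end{proof}

\begin{cor}\label{stabilize}
Under the equivalence of Theorem~\ref{solid}, attaching a fixed basic slice corresponds to adding a distant point of the same sign to the divisor. In particular, $\X_{a,b}\to\X_{a,b+1}$ is an equivalence when $b\geq a$.
\end{cor}

\begin{proof}
Represent the basic slice by a structure over $R\setminus R'$ that is fibered outside one cell $E$ of weight one. Extension by this structure takes $\X_Q$ into $\X_{Q\cup\{E\}}$. The corresponding map of posets adds a point of $E$ to the divisor. Now apply Lemma~\ref{euclid}.
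\end{proof}

By Theorem~\ref{hatcher}, we have also shown that the group of contactomorphisms of a solid torus of type $(a,b)$, relative to its boundary, is equivalent to the loop space $\Omega\Rat_{\min(a,b)}$.

\section{Unknots}

\subsection{Legendrian Unknots}

\begin{thm}\label{main}
The space of Legendrian unknots with $\tb=-1-a-b$ and $r=a-b$ is homotopy equivalent to $U(2)\times\Rat_{\min(a,b)}$.
\end{thm}

\begin{proof}
This space is connected by \cite{EF}, so it equals $\cL\cong U(2)\times\cL^0$. Apply (\ref{LX}) and Theorem~\ref{solid}.
\end{proof}

\subsection{Transversal Unknots}

We use a parametric version of the passage from Legendrian to transversal knots in \cite{EH}.

\begin{thm}
The space of positively transversal unknots with self-linking number $-1-2k$ is homotopy equivalent to $S^3\times\Rat_k$.
\end{thm}

\begin{proof}
This space $\mathcal T$ is connected \cite{El}. The action of $SU(2)$ gives $\mathcal T\cong S^3\times\mathcal T^0$, where $\mathcal T^0$ consists of the knots with a given initial point.

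Fix $T\in\mathcal T$, with a model neighborhood $\ker(d\varphi+\rho^2d\psi)$. For large $j$, perturb the torus $\rho^2=1/j$ to a convex torus with two dividing curves. We get nested solid tori $N_j$ shrinking to $T$. Each is a standard neighborhood of a Legendrian unknot whose transversal push-off is $T$. The complement of $N_j$ therefore has type $(k,b_j)$, where $b_{j+1}=b_j+1$.

By Proposition~\ref{complement} and Corollary~\ref{stabilize}, the maps
$$U(2)\backslash\E(N_j)\to U(2)\backslash\E(N_{j+1})$$
are eventually equivalences between spaces equivalent to $\Rat_k$. The direct limit of the $\E(N_j)$ is a component of the space of germs of contact embeddings along $T$. By the transversal neighborhood theorem with parameters, it is equivalent to the space of knots in $\mathcal T$ equipped with a unit section of $\xi_{std}$, in a fixed homotopy class. Dividing by $U(2)$ amounts to fixing the initial point and the value of the section there. The remaining choice of section is contractible. Hence $\mathcal T^0\simeq\Rat_k$.
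\end{proof}

\subsection{Formal Invariants}

A \dfn{formal Legendrian knot} is a smooth knot together with a homotopy of its derivative, through nonvanishing vector fields along the knot, to a section of $\xi_{std}$. Let $\F$ be the component containing $\cL$. As before, $\F\simeq U(2)\times\F^0$, where in $\F^0$ all data are fixed at the initial point. The space $\F^0$ fibers over the space of based smooth unknots, which is contractible by Theorem~\ref{hatcher}. The fiber is a component of the homotopy fiber of $\Omega S^1\to\Omega S^2$. So $\F^0$ is equivalent to a component of $\Omega^2S^2$.

Call a map \dfn{$k$-connected} if it is bijective on $\pi_j$ for $j<k$ and surjective on $\pi_k$. We will compare $\cL^0\to\F^0$ with the following map.

\begin{thm}[Segal \cite{Se}]\label{segal}
The inclusion of $\Rat_k$ into the degree $k$ component of $\Omega^2S^2$ is $k$-connected.
\end{thm}

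\begin{thm}\label{formal}
Let $k=\min(a,b)$. The map $\cL\to\F$ is $k$-connected, and it is injective on $\pi_1$. If $k=2$, its kernel on $\pi_2$ is infinite cyclic.
\end{thm}

\begin{proof}
We first describe the map in terms of $\X_{a,b}$. Extend $\xi\in\X_{a,b}$ over the neighborhood of a fixed Legendrian unknot $L$. By Theorem~\ref{EM}, it is joined to $\xi_{std}$ by a path $\xi_t$, fixed near the base point and unique up to contractible choice. Gray's isotopy along this path carries $L$ to the corresponding point of $\cL^0$. Its formal class is the loop $t\mapsto\xi_t|_L$ of based maps $L\to S^2$. Restricting $\xi_t$ to a spanning disk identifies this loop with the difference between the Gauss maps of $\xi$ and $\xi_{std}$ on that disk. So $\cL^0\to\F^0$ is equivalent to the map
$$\nu\colon\X_{a,b}\to\operatorname{Map}_\partial(R,S^2)$$
that records the Gauss map along $R\times\{0\}$. The subscript means that boundary values are fixed.

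Next we realize the equivalence $\Div_{a,b}\simeq\X_{a,b}$ by a formula. Take a compact family of pairs $(p,q)$ of coprime monic polynomials, with roots near the center of $R$. Modify $p$ and $q$ near $\partial R$, without creating zeros, so that they equal fixed unimodular functions whose product is $e^{i(\phi-\theta)}$ there. Let $u$ be a function supported in a small neighborhood of the roots. We take it nonnegative near the roots of $p$ and equal to $1$ close to them, and nonpositive near the roots of $q$ and equal to $-1$ close to them. Put
$$\lambda=\re(e^{i\theta}pq\,dz)+\delta^2ux\,dy+\delta u\,d\theta .$$
Where $u=\pm1$, the coefficient of $dx\wedge dy\wedge d\theta$ in $\lambda\wedge d\lambda$ is at least $|pq|^2-\delta^2|pq|+\delta^3$. Elsewhere it is $|pq|^2+O(\delta)$, and $|pq|$ is bounded below. So $\lambda$ is a contact form for small $\delta>0$.

Let $P\in\cP^\circ$ be a system with $(p,q)\in W_P$ whose cells contain the support of $u$. Outside the cells, $\ker\lambda$ is fibered. Over each cell, it is a $C^\infty$-limit of contact structures transverse to the fibers. These are tight \cite{Gi3}, and overtwistedness is an open condition, so $\ker\lambda$ is tight over the cell. All its singular points on that cell have the sign of $u$, so its type there is pure. By the proof of Lemma~\ref{XP}, $\ker\lambda\in\X_P$.

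Any finite complex mapping to $\Div_{a,b}$ lifts, up to homotopy, to $\hocolim W_P$. If the supports are small enough, our formula turns this lift into a map to $\hocolim\X_P$ over the same map to $|\cP^\circ|$. So on homotopy groups, $(p,q)\mapsto\ker\lambda$ induces the isomorphism of Theorem~\ref{solid}.

The Gauss map of $\ker\lambda$ is linearly homotopic to
$$(2\,\overline{pq},\ |q|^2-|p|^2)\in(\C\times\mathbb R)\setminus0.$$
This is the Hopf map applied to $(\bar p,q)\colon R\to\C^2\setminus0$. The Hopf map identifies $\operatorname{Map}_\partial(R,\C^2\setminus0)$, up to equivalence, with a component of $\operatorname{Map}_\partial(R,S^2)$. Conjugating one coordinate is a homeomorphism of $\C^2\setminus0$. So $\nu$ has the same connectivity as $(p,q)\mapsto q/p$. For $a=b$, this is the map of Theorem~\ref{segal}. The general case reduces to this one by adding points, using Lemma~\ref{euclid}.

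Finally, $\pi_1\F^0=\Z$ and $\pi_2\F^0=\pi_4(S^2)=\Z/2$. For $k=0$ the space $\cL^0$ is contractible. For $k\geq1$ the map $\pi_1\cL^0\to\pi_1\F^0$ is a surjection $\Z\to\Z$, hence injective. The universal cover of $\Rat_2$ retracts onto a $2$-sphere \cite{AH}, so for $k=2$ the map on $\pi_2$ is a homomorphism $\Z\to\Z/2$.
\end{proof}

The existence part of this theorem passes to every knot type.

\begin{cor}\label{allknots}
Let $K\subset S^3$ be any Legendrian knot that has been stabilized $k$ times with each sign, and let $1\le j\leq k$. Every $j$-sphere of based formal Legendrian knots at $K$ that is null-homotopic as a sphere of based smooth knots is homotopic to a sphere of Legendrian knots.
\end{cor}

\begin{proof}
Such a sphere is homotopic into the fiber over the smooth knot $K$, which is a component of $\Omega^2S^2$. Write $K=K'\#L$, where $L$ is the unknot with $a=b=k$. Connected sum with $K'$ at the base point identifies the fiber over $L$ with the fiber over $K$, up to equivalence. Apply Theorem~\ref{formal} to $L$, and take the connected sum with $K'$.
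\end{proof}

\end{document}
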